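\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\one}{\mathbf{1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Subcritical sharpness and linear response for real-valued spin models with arbitrary summable interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study ferromagnets with any even single-site measure of super-Gaussian tails and any summable quasi-transitive interaction. For every $\beta<\beta_c$, we prove that the magnetisation created by an arbitrary external field or boundary condition is bounded by a summable kernel applied to that field. This gives finite susceptibility, a Simon inequality, exponential decay of correlations for interactions with an exponential moment, and the exact order of decay for power-law interactions. We also prove that the cluster volume in the random cluster representation has an exponential tail. Sharpness was previously known for general single-site measures only at finite range (Panagiotis and Veitch), and at infinite range only for special classes of measures. The proof rests on a stochastic comparison and does not use the OSSS inequality.
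\end{abstract}

\section{Introduction}

We study ferromagnetic models with real-valued spins and interactions of unrestricted range. Let $V$ be a countably infinite set and let $J_{xy}=J_{yx}\geq0$, with $J_{xx}=0$. We assume throughout that $\sum_yJ_{xy}<\infty$, that the pairs with $J_{xy}>0$ form a connected graph, and that $J$ is invariant under a group $\Gamma$ of permutations of $V$ with finitely many orbits. The single-site measure $\rho$ is \emph{admissible}: it is even, $\rho(\mathbb R\setminus\{0\})>0$, and $\int e^{Lt^2}\dd\rho(t)<\infty$ for every $L>0$. The model on a finite set $\Lambda\subset V$, at inverse temperature $\beta>0$ and in the field $h\in\mathbb R^\Lambda$, is given by
\[
\langle f\rangle^h_{\Lambda,\beta}=\frac1Z\int f(\varphi)\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda}J_{xy}\varphi_x\varphi_y+\sum_{x\in\Lambda}h_x\varphi_x\Big)\prod_{x\in\Lambda}\dd\rho(\varphi_x).
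\]
A boundary condition $\eta$ corresponds to the field $h^\eta_x=\beta\sum_{y\notin\Lambda}J_{xy}\eta_y$. The Ising, Blume--Capel and $P(\varphi)$ models all belong to this family.

A \emph{tempered Gibbs measure} is a probability measure $\nu$ on $\mathbb R^V$ that has $\sup_x\nu[|\varphi_x|]<\infty$ and satisfies the DLR equations. The critical point is
\[
\beta_c=\inf\{\beta:\ \nu[\varphi_x]\neq0\text{ for some tempered Gibbs measure $\nu$ and some }x\in V\}.
\]
It is positive (Remark~\ref{rem:positive}). For nearest-neighbour models on transitive graphs it equals the critical point defined through the plus measure in \cite{PV} (Remark~\ref{rem:betac}).

Subcritical sharpness is the statement that the features of the high-temperature regime persist up to $\beta_c$. Aizenman, Barsky and Fern\'andez \cite{ABF} proved it for the Griffiths--Simon class, which contains the Ising and $\varphi^4$ models, with long-range interactions allowed. See also \cite{DCT} for the Ising model and \cite{GKP} for the nearest-neighbour Blume--Capel model. Panagiotis and Veitch \cite{PV} proved exponential decay of correlations for every admissible $\rho$ when $J$ has finite range. Van Engelenburg, Heeney and Lis \cite{EHL} treated infinite-range interactions for the class of Ellis, Monroe and Newman \cite{EMN}, where the GHS and Simon--Lieb inequalities are available.

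These results leave out infinite-range models such as the Blume--Capel model with many vacancies, or $P(\varphi)$ models with three or more wells. Moreover, on graphs of exponential growth, the decay obtained in \cite{PV} does not imply that the susceptibility is finite. Our main theorem settles both cases, and it places no restriction on the boundary conditions.

\begin{theorem}\label{thm:main}
For every $\beta<\beta_c$ there is a symmetric $\Gamma$-invariant kernel $K:V\times V\to[0,\infty)$ with $\sup_x\sum_yK(x,y)<\infty$ such that, for every finite $\Lambda\subset V$, every $h\in\mathbb R^\Lambda$ and every $x\in\Lambda$,
\begin{equation}\label{eq:main}
\big|\langle\varphi_x\rangle^h_{\Lambda,\beta}\big|\leq\sum_{y\in\Lambda}K(x,y)\,|h_y|.
\end{equation}
In particular, there is a unique tempered Gibbs measure $\langle\cdot\rangle_\beta$, and
\[
\sup_{x\in V}\sum_{y\in V}\langle\varphi_x\varphi_y\rangle_\beta<\infty.
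\]
\end{theorem}

The range of $\beta$ is optimal, because \eqref{eq:main} forces uniqueness at $\beta$ and at all smaller values. When the GHS inequality holds, it gives \eqref{eq:main} with $K$ equal to the two-point function. That choice of $K$ fails in general, already for a single Blume--Capel spin. The kernel of Theorem~\ref{thm:main} can nevertheless replace the two-point function in the classical arguments, as the next result shows.

\begin{corollary}\label{cor:decay}
Let $\beta<\beta_c$ and let $\dist$ be a $\Gamma$-invariant metric on $V$.
\begin{enumerate}[(i)]
\item For every finite $S\subset V$, $x\in S$ and $v\notin S$, we have the Simon inequality
\[
\langle\varphi_x\varphi_v\rangle_\beta\leq\sum_{y\in S,\,z\notin S}K(x,y)\,\beta J_{yz}\,\langle\varphi_z\varphi_v\rangle_\beta.
\]
\item If $\sup_x\sum_yJ_{xy}e^{\theta\dist(x,y)}<\infty$ for some $\theta>0$, then there are $c,C>0$ such that $\sum_y\langle\varphi_x\varphi_y\rangle_\beta\, e^{c\dist(x,y)}\leq C$ for all $x$. Moreover,
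\[
\langle\varphi_x\varphi_y\rangle^{h^\eta}_{\Lambda,\beta}\leq Ce^{-c\dist(x,y)}
\]
whenever $x,y\in\Lambda$, $\dist(x,V\setminus\Lambda)\geq\dist(x,y)$, and $|\eta_z|\leq e^{c\dist(x,z)}$ for all $z$.
\item If $J_{xy}\leq C(1+\dist(x,y))^{-p}$ for some $C,p>0$, then there are $c',C'>0$ such that
\[
c'J_{xy}\leq\langle\varphi_x\varphi_y\rangle_\beta\leq C'(1+\dist(x,y))^{-p}\qquad\text{for all }x,y\in V.
\]
\end{enumerate}
\end{corollary}

The nearest-neighbour case of (ii) contains the main theorem of \cite{PV}.

We work with the random cluster representation used in \cite{GPPS,PV}. It consists of the field $a=|\varphi|$ and an FK-Ising configuration $\omega$ with the random couplings $\beta J_{xy}a_xa_y$. Write $\Psi^0_{\Lambda,\beta}$ for its law at zero field and $C_x$ for the cluster of $x$. The first step is the following theorem, whose analogue for deterministic couplings is due to Hutchcroft \cite{Hut}.

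\begin{theorem}\label{thm:volume}
For every $\beta<\beta_c$ there are $c,C>0$ such that $\Psi^0_{\Lambda,\beta}[|C_x|\geq n]\leq Ce^{-cn}$ for all finite $\Lambda\subset V$, $x\in\Lambda$ and $n\geq1$.
\end{theorem}

The proofs in \cite{Hut,PV} use the OSSS method of Duminil-Copin, Raoufi and Tassion \cite{DRT}. The version in \cite{PV} reveals an edge only after both of its endpoints. At infinite range, exploring a single cluster may then reveal every vertex. We start instead from an idea of Vanneuville \cite{Van} for Bernoulli percolation: penalising a cluster exponentially in its volume shrinks it less than a small decrease of the parameter does. Theorem~\ref{thm:comparison} is a comparison of this kind for spin models. The change of parameter is replaced by a change of single-site measure, and the hypotheses only need to be checked at zero field. An inequality of Wells \cite{Wells} converts the change of measure back into a change of $\beta$.

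Theorem~\ref{thm:volume} concerns zero field, whereas \eqref{eq:main} allows large fields on large sets. To pass from one to the other, we cut the cluster of $x$ away from the region where the field is felt. A second application of the comparison shows that the cost of the cut is a small exponential in the volume of the remaining cluster.

Our constants are not quantitative as $\beta\uparrow\beta_c$. In particular, we do not extend the supercritical mean-field lower bounds of \cite{ABF,EHL,PV}.

\subsection{Paper organisation}

Section~\ref{sec:prelim} contains correlation inequalities and moment bounds, and Section~\ref{sec:rc} sets up the random cluster measure. The comparison inequality is proved in Section~\ref{sec:comparison}. Theorem~\ref{thm:volume}, Theorem~\ref{thm:main} and Corollary~\ref{cor:decay} are proved in Sections~\ref{sec:volume}, \ref{sec:main} and \ref{sec:cor} respectively.

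\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}

Multiplying all spins by a constant $t$ and dividing $\beta J$ by $t^2$ leaves the model and our statements unchanged. We therefore assume from now on that
\[
\beta=1\qquad\text{and}\qquad\sum_yJ_{xy}\leq1\quad\text{for all }x.
\]
We write $\varphi_x=\sigma_xa_x$ with $\sigma_x=\pm1$ and $a_x\geq0$, and identify a single-site measure with the corresponding probability law of $a_x$ on $[0,\infty)$. We call it \emph{disordered} if all its tempered Gibbs measures have mean zero. In these terms, the hypothesis $\beta<\beta_c$ gives the following:
\begin{equation}\label{eq:hyp}
\text{for some $s>1$, the law of $s^2a$ under $\rho$ is disordered.}
\end{equation}

Vectors on $\Lambda$ are extended by zero to $V$, and $(f,f')=\sum_xf_xf'_x$. The letter $b$ always denotes a non-negative field, and $m_x(\Lambda,b)=\langle\varphi_x\rangle^b_\Lambda$. We set
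\[
Q=\sum_{n\geq0}2^{-n}J^n,\qquad\bar b=Qb.
\]
The matrix $Q$ is symmetric with row sums at most $2$, and
\begin{equation}\label{eq:harnack}
b\leq\bar b,\qquad J\bar b\leq2\bar b.
\end{equation}
Constants $c,C$ may change from line to line. They never depend on $\Lambda$, on the field or on the vertex.

\subsection{Correlation inequalities}

We use the following classical facts \cite{Gin,GJ}. By the FKG inequality, $\langle\cdot\rangle^h_\Lambda$ is stochastically increasing in $h$, so that $|\langle\varphi_x\rangle^h_\Lambda|\leq m_x(\Lambda,|h|)$. By the Griffiths--Ginibre inequalities, $m_x(\Lambda,b)$ and $\langle\varphi_x\varphi_y\rangle^b_\Lambda$ are non-negative and non-decreasing in $\Lambda$, $b$ and $J$, and $\langle\varphi_x\varphi_y\rangle^h_\Lambda\leq\langle\varphi_x\varphi_y\rangle^{|h|}_\Lambda$. We also need Wells' inequality \cite{Wells,MSW}, whose short proof we recall.

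\begin{proposition}\label{prop:wells}
Let $\mu,\mu'$ be admissible, and suppose that
\[
\iint(a+a')^n(a-a')^{n'}\dd\mu(a)\,\dd\mu'(a')\geq0\qquad\text{for all odd }n,n'\geq1.
\]
Then $m_x(\Lambda,b)$ is at least as large for $\mu$ as it is for $\mu'$.
\end{proposition}

\begin{proof}
Take independent fields $\varphi,\varphi'$ for the two models, and put $t=\varphi+\varphi'$ and $q=\varphi-\varphi'$. The difference of the magnetisations is a positive multiple of the integral of $q_x\exp(\frac12\sum_{\{y,z\}}J_{yz}(t_yt_z+q_yq_z)+(b,t))$ against the single-site measures. Expanding the exponential gives a non-negative combination of products of single-site integrals of $t^nq^{n'}$. Such an integral vanishes if $n+n'$ is odd, and is non-negative if $n,n'$ are both even. If both are odd, it is the average of the integrals in the statement for $(n,n')$ and $(n',n)$.
\end{proof}

\subsection{Regularity and infinite-volume measures}

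The regularity estimates of \cite{PVreg} require slightly more than summability of $J$. The weaker bounds below suffice for us. The first uses the one-site method familiar from \cite{BH}.

\begin{lemma}\label{lem:reg}
Let $p\geq1$, and allow the single-site measure $\rho_x$ to depend on $x$. Then
\[
\big(\langle a_x^p\rangle^b_\Lambda\big)^{1/p}\leq C(1+\bar b_x),
\]
where $C$ depends only on $p$ and on an upper bound for $\max_y\int e^{2a^2}\dd\rho_y$.
\end{lemma}

\begin{proof}
Condition on the spins other than $\varphi_x$, and let $t=b_x+(J\varphi)_x$. Since $1\leq\cosh(ta)\leq e^{a^2+t^2/4}$, the conditional mean of $e^{a_x^2-t^2/4}$ is at most $\int e^{2a^2}\dd\rho_x$. If $a_x\geq|t|/2$, then $(a_x-|t|/2)^2\leq a_x^2-t^2/4$. Hence $(a_x-|t|/2)_+$ has bounded $L^p$ norm. The norms $n_x=\|a_x\|_p$ therefore satisfy $n\leq C+\frac12b+\frac12Jn$, and we iterate this inequality.
\end{proof}

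\begin{lemma}\label{lem:psi}
For every admissible $\rho$ there is a non-decreasing function $\psi$, with $\psi(a)\geq1+a^2$ and $\psi(a)/a^2\to\infty$ as $a\to\infty$, such that the following holds. Write $\psi(S)=\sum_{x\in S}\psi(a_x)$. For every $L>0$ there is $C_L$ such that $\langle e^{L\psi(S)}\rangle^0_\Lambda\leq C_L^{|S|}$ for all $S\subset\Lambda$.
\end{lemma}

\begin{proof}
Choose increasing numbers $T_k\geq k$ with $\int_{a\geq T_k}e^{k^2a^2}\dd\rho\leq2^{-k}$, and let $\psi(a)=1+a^2(1+\#\{k\geq1:T_k\leq a\})$. Then $\psi(a)\leq1+a^2+a^3$, and $e^{L\psi}\rho$ is admissible for every $L$. For $X=L\psi(S)$, Jensen's inequality gives $\log\langle e^X\rangle\leq\langle Xe^X\rangle/\langle e^X\rangle$. The right-hand side is the mean of $X$ in the model whose single-site measure on $S$ is proportional to $e^{L\psi}\rho$. By Lemma~\ref{lem:reg} it is at most a constant times $|S|$.
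\end{proof}

The definition of $\beta_c$ enters our argument only through the next lemma.

\begin{lemma}\label{lem:small}
Suppose that $\rho$ is disordered. For every $\eps>0$ there is $\delta>0$ such that $m_x(\Lambda,b)\leq\eps$ whenever $\bar b_x\leq\delta$.
\end{lemma}

\begin{proof}
Suppose not. As there are finitely many orbits, we can find a vertex $o$ and pairs $(\Lambda_n,b^n)$ with $\bar b^n_o\to0$ and $m_o(\Lambda_n,b^n)>\eps$. By enlarging $\Lambda_n$, we may assume that $\Lambda_n\nearrow V$. Connectedness and \eqref{eq:harnack} give $\bar b^n_x\to0$ for every $x$. By Lemma~\ref{lem:reg}, a subsequence of the measures converges weakly to some $\nu$ with $\sup_x\nu[\varphi_x^2]<\infty$ and $\nu[\varphi_o]\geq\eps$.

For every $x$ and every finite $S$, Lemma~\ref{lem:reg} and \eqref{eq:harnack} also give
\[
\limsup_{n\to\infty}\sum_{y\in\Lambda_n\setminus S}J_{xy}\langle a_y\rangle^{b^n}_{\Lambda_n}\leq C\sum_{y\notin S}J_{xy}.
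\]
Hence, for each finite $\Lambda'$, the fields $b^n_x+\sum_{y\notin\Lambda'}J_{xy}\varphi_y$ with $x\in\Lambda'$ converge in law, jointly with the spins, to the boundary fields under $\nu$. For bounded $f$, the map $h\mapsto\langle f\rangle^h_{\Lambda'}$ is bounded and continuous, so the DLR equations pass to the limit. Thus $\nu$ is a tempered Gibbs measure with non-zero mean, a contradiction.
\end{proof}

\begin{remark}\label{rem:betac}
Consider a nearest-neighbour model on a transitive graph, with graph distance $\dist$ and origin $o$. The plus measure $\nu^+$ of \cite{PV} is regular, hence tempered. By \cite[Proposition 2.5]{PV}, for large $L$ it is the limit of the measures with boundary condition $\eta_y=e^{L\dist(o,y)}$. If $\nu$ is any tempered Gibbs measure and $L$ is large, the Borel--Cantelli lemma shows that $\nu$-almost surely $\varphi_y\leq\eta_y$ for all but finitely many $y$. So $\nu^+$ dominates $\nu$, and the two definitions of $\beta_c$ agree.
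\end{remark}

\section{Random cluster measure}\label{sec:rc}

\subsection{Definition and Markov property}

An \emph{environment} is a triple $\xi=(\Lambda,b,d)$, where $\Lambda$ is finite and $b,d\in[0,\infty)^\Lambda$. It describes the spin model in the field $b$ with single-site measures $e^{-d_xa}\dd\rho(a)$. We call $\xi$ \emph{free} if $b=0$.

Add a ghost vertex $\g$, with $a_\g=1$ and $J_{x\g}=b_x$. The edges are all pairs in $\Lambda\cup\{\g\}$. The random cluster measure is
\begin{equation}\label{eq:rc}
\dd\Psi_\xi(a,\omega)=\frac{2^{k(\omega)}}{Z_\xi}\prod_{xy}e^{-J_{xy}a_xa_y}\big(e^{2J_{xy}a_xa_y}-1\big)^{\omega_{xy}}\prod_{x\in\Lambda}e^{-d_xa_x}\dd\rho(a_x),
\end{equation}
where $\omega_{xy}\in\{0,1\}$ and $k(\omega)$ counts the clusters that do not contain $\g$. We write $\Psi_{\Lambda,b}$ when $d=0$.

Let $\cC\subset\Lambda$ be the set of vertices connected to $\g$, and let $C_x$ be the cluster of $x$ when the ghost edges are ignored. We put
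\[
\zeta=a\one_\cC,\qquad a(S)=\sum_{x\in S}a_x,\qquad(w,a)_S=\sum_{x\in S}w_xa_x.
\]
Almost surely $\cC=\{x:\zeta_x>0\}$. By the Edwards--Sokal coupling \cite{Gri}, the spin model is obtained by giving the sign $+$ to $\cC$ and independent uniform signs to the other clusters, and $Z_\xi$ is its partition function. In particular, $\zeta$ is the conditional mean of $\varphi$ given $(a,\omega)$, and $m_x(\Lambda,b)=\Psi_{\Lambda,b}[\zeta_x]$. Given $a$, the configuration $\omega$ is FK-Ising. It is thus stochastically increasing in the couplings $J_{xy}a_xa_y$, and dominated by independent edges with probabilities $1-e^{-2J_{xy}a_xa_y}$.

All our conditioning arguments use two rules that can be read off \eqref{eq:rc}. Suppose that $a_x$ is known, where possibly $x=\g$.
\begin{itemize}
\item An edge $xy$ that is known to be closed adds $J_{xy}a_x$ to $d_y$.
\item If $x\in\Lambda$ is known to be connected to $\g$, then an unrevealed edge $xy$ is parallel to $\g y$. Merging the two adds $J_{xy}a_x$ to $b_y$.
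\end{itemize}
For example, given $\zeta$, the configuration outside $\cC$ has the law associated with the free environment
\begin{equation}\label{eq:markov}
\xi[\zeta]=(\Lambda\setminus\cC,\ 0,\ d+b+J\zeta).
\end{equation}

\subsection{Monotonicity}

Let $A:(0,1)\to[0,\infty)$ be the quantile function of $\rho$. We can write $a_x=A(u_x)$, where the a priori law of the \emph{label} $u_x$ is uniform. In the next lemma the a priori laws of the labels are arbitrary, subject to admissibility, and may depend on the site. The lemma is a form of the FKG inequality for the absolute value field; compare \cite{LO,GPPS}.

\begin{lemma}\label{lem:mono}
Each of the following operations stochastically increases $(a,\omega)$.
\begin{enumerate}[(i)]
\item Increasing $b$ or $J$, or enlarging $\Lambda$.
\item Multiplying the a priori law of a label by a non-decreasing function, for instance by decreasing $d$.
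\item Multiplying $A$ by a bounded non-decreasing function that is at least $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G(L)$ be the logarithm of the Ising partition function on $\Lambda\cup\{\g\}$ with couplings $L=(L_{xy})\geq0$. By Griffiths' inequalities, all first and second partial derivatives of $G$ are non-negative. With respect to a product measure, $u$ has density proportional to $e^{G(L)}$, where $L_{xy}=J_{xy}a_xa_y$. This density is log-supermodular, so $u$ satisfies the FKG inequality.

Enlarging $\Lambda$ amounts to increasing some couplings from zero. Operations (i) and (iii) replace $L$ by $L+L'$, where $L'\geq0$ is non-decreasing in $u$. Then $G(L+L')-G(L)$ is non-decreasing in $u$. So all three operations multiply the density of $u$ by a non-decreasing function, and $u$ increases stochastically. Hence so do $a$ and the couplings, and therefore so does $\omega$.
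\end{proof}

\section{The comparison inequality}\label{sec:comparison}

From now on, a superscript $i\in\{1,2\}$ on $\Psi$, $Z$ or $m$ indicates that the single-site measure is $\rho_i$.

\begin{theorem}\label{thm:comparison}
Let $\rho_1,\rho_2$ be admissible and let $0<\alpha\leq\lambda$. Assume that $\dd\rho_2=e^{\lambda a}g(a)\dd\rho_1$ with $g$ non-decreasing. Assume also that, for every free environment $\xi$ and every vertex $x$ of it,
\begin{equation}\label{eq:free}
\Psi^2_\xi\big[a_x(1-e^{-\alpha a(C_x)})\big]\leq\min\big\{\lambda-\alpha,\ \Psi^2_\xi[a_x]-\Psi^1_\xi[a_x]\big\}.
\end{equation}
Then, for every environment $\xi=(\Lambda,b,d)$ and every $w\in[0,\alpha]^\Lambda$,
\begin{equation}\label{eq:comparison}
\Psi^1_\xi\big[e^{(w,\zeta)}\big]\,\Psi^2_\xi\big[e^{-(w,\zeta)}\big]\leq1.
\end{equation}
\end{theorem}

\begin{proof}
Let $\hat Z_\xi=Z^2_\xi\,\Psi^2_\xi[e^{-(w,\zeta)}]$, and let $\hat\Psi_\xi$ be the probability measure proportional to $e^{-(w,\zeta)}\Psi^2_\xi$. Define a law $\Theta_\xi$ on pairs $(a,\zeta)$ as follows. Sample $\zeta$ from $\hat\Psi_\xi$, set $a=\zeta$ on $\cC$, and sample $a$ outside $\cC$ from $\Psi^1_{\xi[\zeta]}$. We claim that
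\begin{equation}\label{eq:claim}
\Psi^1_\xi[f]\leq\Theta_\xi[f]
\end{equation}
for every non-decreasing function $f(a,\zeta)$ of at most linear growth. By monotone convergence, \eqref{eq:claim} extends to $f=e^{(w,\zeta)}$, and this is \eqref{eq:comparison}.

\medskip\noindent\emph{Step 1: derivatives of the partition functions.}
We have $\partial_{b_x}\log Z^1_\xi=\Psi^1_\xi[\zeta_x]$ and $-\partial_{d_x}\log Z^1_\xi=\Psi^1_\xi[a_x]$. Likewise $-\partial_{d_x}\log\hat Z_\xi=\hat\Psi_\xi[a_x]$. After summing over the ghost edges, each cluster $C$ of the remaining edges contributes to $\hat Z_\xi$ the factor
\[
2e^{-(b,a)_C}+2\sinh\big((b,a)_C\big)\,e^{-(w,a)_C}.
\]
The second term corresponds to $C\subset\cC$. Differentiating and using $\cosh t=\sinh t+e^{-t}$, we find
\[
\partial_{b_x}\log\hat Z_\xi=\hat\Psi_\xi\Big[\zeta_x-\one_{x\notin\cC}\,a_x\big(1-e^{-(w,a)_{C_x}}\big)\Big].
\]
Under $\hat\Psi_\xi$ and given $\zeta$, the configuration outside $\cC$ has law $\Psi^2_{\xi[\zeta]}$, and $\xi[\zeta]$ is free. The two bounds in \eqref{eq:free} therefore give, for every environment $\xi$,
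\begin{align}
\partial_{b_x}\log\hat Z_\xi&\geq\Theta_\xi[\zeta_x]-(\lambda-\alpha),\label{eq:d1}\\
(\partial_{b_x}-\partial_{d_x})\log\hat Z_\xi&\geq\Theta_\xi[\zeta_x+a_x].\label{eq:d2}
\end{align}

\noindent\emph{Step 2: interpolation at one ghost edge.}
We prove \eqref{eq:claim} by induction on $|\Lambda|$ and, for fixed $|\Lambda|$, on the size of the support of $b$. If $b=0$, the two laws coincide. Otherwise fix $y$ with $b_y>0$, and put $L=b_y+d_y$. For $t\in[0,b_y]$, let $\xi_t$ be obtained from $\xi$ by replacing $(b_y,d_y)$ with $(t,L-t)$. For $v\geq0$, let
\[
\xi^v=(\Lambda\setminus\{y\},\ b+vJ_{y\,\cdot},\ d),
\]
and let $f_v$ be $f$ with $a_y=\zeta_y=v$. Then $\xi_{b_y}=\xi$, and the induction hypothesis applies to $\xi_0$ and to every $\xi^v$. Set
\[
U(v)=\Psi^1_{\xi^v}[f_v],\quad\hat U(v)=\Theta_{\xi^v}[f_v],\quad F(t)=\Psi^1_{\xi_t}[f],\quad\hat F(t)=\Theta_{\xi_t}[f].
\]

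In $\xi_t$, the weight of the edge $y\g$ times the factor $e^{-(L-t)a_y}$ equals $e^{-La_y}$ if the edge is closed, and $e^{-La_y}(e^{2ta_y}-1)$ if it is open. Also, $\xi_t[\zeta]$ does not depend on $t$, and it equals $\xi^v[\zeta|_{\Lambda\setminus\{y\}}]$ when $\zeta_y=v>0$. Splitting according to the state of $y\g$ gives
\begin{align*}
Z^1_{\xi_t}F(t)&=Z^1_{\xi_0}F(0)+\int e^{-Lv}(e^{2tv}-1)\,Z^1_{\xi^v}\,U(v)\,\dd\rho_1(v),\\
\hat Z_{\xi_t}\hat F(t)&=\hat Z_{\xi_0}\hat F(0)+\int e^{-Lv}(e^{2tv}-1)\,e^{-w_yv}\hat Z_{\xi^v}\,\hat U(v)\,\dd\rho_2(v).
\end{align*}
We differentiate these identities, and the same identities for $f=1$. This yields
\begin{equation}\label{eq:ode}
F'=R\,(\pi[U]-F),\qquad\hat F'=\hat R\,(\hat\pi[\hat U]-\hat F).
\end{equation}
Here $R=\partial_t\log Z^1_{\xi_t}$ and $\hat R=\partial_t\log\hat Z_{\xi_t}$ are positive, and $\pi,\hat\pi$ are the probability measures
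\[
\dd\pi\propto ve^{(2t-L)v}Z^1_{\xi^v}\,\dd\rho_1(v),\qquad\dd\hat\pi\propto ve^{(2t-L-w_y)v}\hat Z_{\xi^v}\,\dd\rho_2(v).
\]
The super-Gaussian tails justify the differentiation, and show that all terms in \eqref{eq:ode} are continuous in $t$.

\medskip\noindent\emph{Step 3: comparison of the two equations.}
By \eqref{eq:d1} and the induction hypothesis,
\[
\partial_v\log\frac{\hat Z_{\xi^v}}{Z^1_{\xi^v}}\geq\sum_{x\in\Lambda\setminus\{y\}}J_{yx}\Big(\Theta_{\xi^v}[\zeta_x]-\Psi^1_{\xi^v}[\zeta_x]-(\lambda-\alpha)\Big)\geq-(\lambda-\alpha).
\]
Hence the density $\dd\hat\pi/\dd\pi$, which is proportional to $g(v)e^{(\lambda-w_y)v}\hat Z_{\xi^v}/Z^1_{\xi^v}$, is non-decreasing. The function $U$ is non-decreasing by Lemma~\ref{lem:mono}, and $\hat U\geq U$ by induction. It follows that $\hat\pi[\hat U]\geq\hat\pi[U]\geq\pi[U]$.

Lemma~\ref{lem:mono} also shows that $F$ is non-decreasing, so $N:=\pi[U]-F\geq0$. By \eqref{eq:ode} and the induction hypothesis for $\xi_0$, the difference $\Delta=\hat F-F$ satisfies
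\begin{equation}\label{eq:gronwall}
\Delta'\geq(\hat R-R)N-\hat R\Delta,\qquad\Delta(0)\geq0.
\end{equation}
First take $f=\zeta_y+a_y$. Then $R=F$, and $\hat R\geq\hat F$ by \eqref{eq:d2}, so $\hat R-R\geq\Delta$. Thus $\Delta'\geq(N-\hat R)\Delta$, which forces $\Delta\geq0$. Consequently $\hat R\geq R$ on $[0,b_y]$.

The functions $R$ and $\hat R$ do not depend on $f$. For general $f$, \eqref{eq:gronwall} now gives $\Delta'\geq-\hat R\Delta$, so $\Delta(b_y)\geq0$. This is \eqref{eq:claim}.
\end{proof}

\section{Subcritical sharpness for the random cluster model}\label{sec:volume}

In this section and the next we assume \eqref{eq:hyp}. We first construct measures $\rho_1,\rho_2$ that satisfy the hypotheses of Theorem~\ref{thm:comparison} and lie between $\rho$ and the disordered measure in \eqref{eq:hyp}. We then deduce Theorem~\ref{thm:volume}.

Recall that $A$ is the quantile function of $\rho$. For small $\eps,\lambda>0$, let
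\[
A_1(u)=\begin{cases}A(u)&\text{if }u\leq\eps,\\ sA(u)&\text{if }u>\eps.\end{cases}
\]
Let $\rho_1$ be the law of $A_1(u)$ for uniform $u$. Let $\rho_2$ be its law when $u$ has density proportional to $\one_{u>\eps}e^{\lambda A_1(u)}$. Both are admissible. Since $A_1$ is non-decreasing, $\dd\rho_2=e^{\lambda a}g(a)\dd\rho_1$ with $g$ non-decreasing. By Lemma~\ref{lem:mono}(iii),
\begin{equation}\label{eq:dom}
\Psi_\xi\text{ is stochastically dominated by }\Psi^1_\xi\text{ for every }\xi.
\end{equation}

\begin{lemma}\label{lem:wells}
If $\eps$ and $\lambda$ are small enough, then $m^2_x(\Lambda,b)$ is at most the corresponding magnetisation for the law of $s^2a$ under $\rho$. In particular, the conclusion of Lemma~\ref{lem:small} holds for $\rho_2$.
\end{lemma}

\begin{proof}
Let $n,n'$ be odd, and put $N=n+n'\geq2$ and $\tau=\sqrt s$. Write $a=A(u)$ and $a'=A(u')$, and set
\[
P(a,a')=(\tau a+a'/\tau)^n(\tau a-a'/\tau)^{n'},\qquad P_0(a,a')=\one_{a>a'}(a+a')^n(a-a')^{n'}.
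\]
Let $I_+$ and $I_-$ be the integrals of the positive and negative parts of $P$ against $\one_{u'>\eps}e^{\lambda sa'}\dd u\,\dd u'$. By homogeneity and Proposition~\ref{prop:wells}, it suffices to show that $I_-\leq I_+$ for all $n,n'$. We assume that $\eps\leq1/2$ and $\lambda s\leq1$. Fix $\theta$ with $1<\theta<\theta_0:=(\tau+1/\tau)/2$. For $\ell\in(0,1)$, let
\[
M=\iint\one_{a\geq\ell}\,P_0(a,a')\,\dd u\,\dd u'.
\]

We begin with two lower bounds on $I_+$. Take $u_0\in[1/2,1)$ with $A(u_0)>0$. Integrating over $u_0<u'<u$ gives $I_+\geq c^N$, where $c>0$ depends only on $\rho$ and $s$.

Next let $\delta=(\theta_0-\theta)\ell$. If $a\geq\ell$, $a''<a$ and $|a'-a''|\leq\delta$, then
\[
\tau a+a'/\tau\geq\theta_0(a+a'')-\delta\geq\theta(a+a''),\qquad\tau a-a'/\tau\geq\tau a-a''-\delta\geq\theta(a-a''),
\]
so $P(a,a')\geq\theta^NP_0(a,a'')$. Choose $\eps_0>0$ such that $A$ varies by at most $\delta$ on $(0,\eps_0]$, and suppose that $\eps<\eps_0$. For $a''=A(u'')$, we apply the last bound with $u'=u''$ if $u''>\eps_0$, and average it over $u'\in(\eps,\eps_0]$ if $u''\leq\eps_0$. This gives
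\begin{equation}\label{eq:Iplus}
I_+\geq(1-\eps/\eps_0)\,\theta^NM.
\end{equation}

If $P(a,a')<0$, then $a'>\tau^2a$, and hence $|P(a,a')|\leq P_0(a',a)$. Let $L\geq1$, and split the integral according to whether $a'<\ell$, $\ell\leq a'\leq LN$ or $a'>LN$. In the last range $(2a')^Ne^{a'}\leq e^{-LN}e^{4a'^2}$. Therefore
\[
I_-\leq e\,(2\ell)^N+e^{\lambda sLN}M+e^{-LN}\int e^{4a^2}\dd\rho.
\]
Choose $\ell$ small and $L$ large, so that the first and third terms add up to at most $(1-\theta^{-1/2})c^N$ for all $N\geq2$. Then choose $\lambda$ and $\eps$ so that $e^{\lambda sL}$ and $(1-\eps/\eps_0)^{-1}$ are both at most $\theta^{1/2}$. By \eqref{eq:Iplus}, the middle term is at most $\theta^{(1-N)/2}I_+\leq\theta^{-1/2}I_+$. Thus $I_-\leq I_+$.
\end{proof}

We fix such $\eps$ and $\lambda$ from now on.

\begin{lemma}\label{lem:verify}
There is $\alpha\in(0,\lambda]$ for which \eqref{eq:free} holds.
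\end{lemma}

\begin{proof}
Let $\xi=(\Lambda,0,d)$ be free. We first show that
\begin{equation}\label{eq:gap}
\Psi^1_\xi[a_x]\leq(1-\gamma)\Psi^2_\xi[a_x]
\end{equation}
for some $\gamma>0$ independent of $\xi$ and $x$. Consider the spin model associated with $\Psi^1_\xi$, and let $t=(J\varphi)_x$. By Lemmas~\ref{lem:reg} and \ref{lem:mono}, there is a constant $L$ such that $|t|\leq L$ with probability at least $1/2$. Given the other spins, $u_x$ has density proportional to $\cosh(tA_1(u))e^{-d_xA_1(u)}$, and the last factor is non-increasing in $u$. Hence
\[
\Psi^1_\xi[u_x\leq\eps]\geq p:=\frac{\eps}{2\int\cosh(La)\,\dd\rho_1}.
\]
Let $M=\Psi^1_\xi[a_x\mid u_x>\eps]$. Then $M\geq sA(\eps)$, while $a_x\leq A(\eps)$ on the event $u_x\leq\eps$. So $\Psi^1_\xi[a_x]\leq(1-p(1-1/s))M$. Lemma~\ref{lem:mono}(ii) gives $M\leq\Psi^2_\xi[a_x]$, and \eqref{eq:gap} follows.

Next, apply Lemma~\ref{lem:mono}(ii) to the model whose single-site measure at $x$ is biased by $a_x$. This gives the first inequality in
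\begin{equation}\label{eq:ratio}
\frac{\Psi^2_\xi[a_x(1-e^{-\alpha a(C_x)})]}{\Psi^2_\xi[a_x]}\leq\frac{\Psi^2_{\Lambda,0}[a_x(1-e^{-\alpha a(C_x)})]}{\Psi^2_{\Lambda,0}[a_x]}\leq\frac{m^2_x(\Lambda,\alpha\one_\Lambda)}{\int a\,\dd\rho_2}.
\end{equation}
The second follows from Lemma~\ref{lem:mono}(i), the bound $1-e^{-t}\leq\tanh t$ for $t\geq0$, and the identity
\[
m^2_x(\Lambda,\alpha\one_\Lambda)=\Psi^2_{\Lambda,\alpha\one_\Lambda}\big[a_x\tanh(\alpha a(C_x))\big].
\]
Since $Q(\alpha\one_\Lambda)\leq2\alpha$, Lemma~\ref{lem:wells} shows that the right-hand side of \eqref{eq:ratio} tends to $0$ as $\alpha\to0$, uniformly in $\Lambda$ and $x$. Together with \eqref{eq:gap} and $\Psi^2_\xi[a_x]\leq C$, this proves \eqref{eq:free} for small $\alpha$.
\end{proof}

Fix this $\alpha$, and let $\psi$ be the function given by Lemma~\ref{lem:psi} for $\rho_1$. Note that $|S|\leq\psi(S)$ and $a(S)\leq\psi(S)$. In view of \eqref{eq:dom}, the next proposition implies Theorem~\ref{thm:volume}.

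\begin{proposition}\label{prop:tails}
There are $c_0,C>0$ such that $\Psi^1_{\Lambda,0}[e^{c_0\psi(C_o)}]\leq C$ for all finite $\Lambda$ and all $o\in\Lambda$.
\end{proposition}

\begin{proof}
Write $\mathbb E=\Psi^1_{\Lambda,0}$. Given $a_o$, the vertex $o$ acts as the ghost of the environment $\xi=(\Lambda\setminus\{o\},b,0)$, where $b=a_oJ_{o\,\cdot}$. Domination by independent edges, Jensen's inequality and Lemma~\ref{lem:reg} give
\[
\Psi^2_\xi[\cC=\emptyset]\geq\Psi^2_\xi[e^{-2(b,a)}]\geq e^{-Ca_o(1+a_o)}.
\]
Theorem~\ref{thm:comparison} with $w\equiv\alpha$ then yields $\mathbb E[e^{\alpha a(C_o)}\mid a_o]\leq e^{\alpha a_o+Ca_o(1+a_o)}$. By Lemma~\ref{lem:psi},
\begin{equation}\label{eq:mass}
\mathbb E[e^{\alpha a(C_o)}]\leq C.
\end{equation}

To pass from $a(C_o)$ to $\psi(C_o)$ we count trees, as in a cluster expansion. If $|C_o|=n$, then $C_o$ is spanned by an open tree $\mathcal T$ with $n$ vertices, rooted at $o$. Let $k_x$ be the number of children of $x$. Given $a$, the probability that $\mathcal T$ is open is at most
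\[
\prod_{xy\in\mathcal T}2J_{xy}a_xa_y\leq2^{n-1}\prod_{xy\in\mathcal T}J_{xy}\prod_{x\in\mathcal T}k_x!\,e^{a_x}\prod_{x\in\mathcal T\setminus\{o\}}a_x.
\]
The sum over $\mathcal T$ of $\prod J_{xy}\prod k_x!$ is at most the number of plane trees with $n$ vertices, which is at most $4^{n-1}$. Thus, for every function $f\geq0$,
\[
\mathbb E\Big[\one_{|C_o|=n}\prod_{x\in C_o}f(a_x)\Big]\leq8^{n-1}\max_{S\ni o,\,|S|=n}\mathbb E\Big[\prod_{x\in S}e^{a_x}f(a_x)\prod_{x\in S\setminus\{o\}}a_x\Big].
\]
Take $f(a)=e^{-La}$, for which $af(a)\leq1/L$, and then $f=e^\psi$. Lemma~\ref{lem:psi} gives
\begin{equation}\label{eq:trees}
\mathbb E[\one_{|C_o|=n}\,e^{-La(C_o)}]\leq C^nL^{1-n},\qquad\mathbb E[\one_{|C_o|=n}\,e^{\psi(C_o)}]\leq C^n,
\end{equation}
with $C$ independent of $L$. Fix $L$ large. Using the first bound on the event $a(C_o)\leq n/L$, and \eqref{eq:mass} on its complement, we obtain $\mathbb E[\one_{|C_o|=n}]\leq Ce^{-cn}$. By H\"older's inequality and the second bound in \eqref{eq:trees},
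\[
\mathbb E[\one_{|C_o|=n}\,e^{c_0\psi(C_o)}]\leq C^{c_0n}(Ce^{-cn})^{1-c_0}.
\]
This is summable in $n$ when $c_0$ is small.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We now bound the magnetisation in an arbitrary field by a zero-field expectation. Let $\kappa=\min\{\alpha/3,c_0/8\}$.

\begin{proposition}\label{prop:cut}
There is $C>0$ such that, for all finite $\Lambda$, all $b\geq0$ and all $o\in\Lambda$,
\[
m^1_o(\Lambda,b)\leq C\,\Psi^1_{\Lambda,0}\Big[e^{7\kappa\psi(C_o)}\sum_{x\in C_o}\bar b_x\Big].
\]
\end{proposition}

We need one more property of the random cluster measure, valid for any admissible single-site measure.

\begin{lemma}\label{lem:finite}
For every non-negative function $X$ of $(C_o,a|_{C_o})$, we have $\Psi_{\Lambda,b}[X\one_{o\notin\cC}]\leq\Psi_{\Lambda,0}[X]$.
\end{lemma}

\begin{proof}
Fix $C_o=S$ and the values $a|_S$, and let $d=J(a\one_S)$. By \eqref{eq:rc}, the ratio of the weights given to this outcome on the two sides is
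\[
e^{-(b,a)_S}\,\frac{Z_{(\Lambda\setminus S,b,d)}/Z_{(\Lambda\setminus S,0,d)}}{Z_{(\Lambda,b,0)}/Z_{(\Lambda,0,0)}}.
\]
The logarithm of the numerator is $\int_0^1\Psi_{(\Lambda\setminus S,tb,d)}[(b,\zeta)]\,\dd t$, and similarly for the denominator. By Lemma~\ref{lem:mono}, the ratio is at most $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cut}]
Write $\Psi=\Psi^1_{\Lambda,b}$, and let $C_1\geq1$ be the constant of Lemma~\ref{lem:reg} for $\rho_1$ and $p=3$.

\medskip\noindent\emph{Step 1: parameters.}
Call an edge $xy$ of $\Lambda$ \emph{short} if $J_{xy}\geq1/T$. All other edges, including the ghost edges, are \emph{long}. The quantity $\eps_T=\max_x\sum_{y\in V}J_{xy}\one_{J_{xy}<1/T}$ tends to $0$ as $T\to\infty$. Since $\psi(a)/a^2\to\infty$, we can fix $T\geq1$ such that
\begin{equation}\label{eq:T}
50\,C_1(1+a^2)(\eps_T+\one_{a>T})\leq\kappa\psi(a)\qquad\text{for all }a\geq0.
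\end{equation}
Then fix an integer $r$ with $\kappa r\geq2T+1/\kappa$. For $S\subset\Lambda$, let $S^+$ be the set of vertices within $r$ short edges of $S$. Each vertex meets at most $T$ short edges, so $|S^+|\leq(1+T)^r|S|$.

Let $D=\{x\in\Lambda:\bar b_x\leq\delta\}$. By \eqref{eq:harnack}, $\bar b_y\leq2T\bar b_x$ for every short edge $xy$, so $\bar b\leq(2T)^r\delta$ on $D^+$. By Lemma~\ref{lem:wells}, we can fix $\delta\in(0,1)$, independently of $\Lambda$ and $b$, such that
\begin{equation}\label{eq:deep}
\bar b_x\leq\frac{\kappa}{4C_1}\quad\text{and}\quad m^2_x(\Lambda,b)\leq(1+T)^{-r}\qquad\text{for all }x\in D^+.
\end{equation}
If $o\notin D$, then $m^1_o(\Lambda,b)\leq2C_1\bar b_o/\delta$ by Lemma~\ref{lem:reg}, and we are done. So assume that $o\in D$.

\medskip\noindent\emph{Step 2: the cut.}
Fix $a$. Call an oriented edge $(x,y)$ \emph{regular} if it is short and $a_x\leq T$. Let $\omega$ be a configuration with $o\in\cC$. Let $B_0$ be the set of vertices joined to $o$ by an open path inside $D$. Define $B_{j+1}$ by adding to $B_j$ the heads of all open regular edges with tail in $B_j$. Take the smallest $j\in\{0,\dots,r-1\}$ such that
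\[
r\,a(B_{j+1}\setminus B_j)\leq a(B_r);
\]
it exists by the pigeonhole principle. Let $G$ be the set of vertices of $\Lambda\setminus B_j$ joined to $\g$ by an open path avoiding $B_j$. Let $F$ be the set of open edges from $B_j$ to $G\cup\{\g\}$, oriented in this direction, and let $\omega'$ be $\omega$ with $F$ closed.

In $\omega'$ the set of vertices connected to $\g$ is $G$, and the cluster $C'$ of $o$ contains $B_j$. Reopening $F$ merges these two clusters. So $k(\omega)=k(\omega')-1$ and $B_r\subset C'\cup G$. Moreover $B_r\subset W:=(C'\cap D)^+$. Let $Y(F)$ be the set of heads of the regular edges of $F$. Then $F$ is a set of edges from $C'\cap W$ to $G\cup\{\g\}$, with the following two properties.
\begin{enumerate}[(a)]
\item $r\,a(Y(F))\leq a(C')+a(G\cap W)$.
\item Either $C'$ contains a vertex $x$ with $\bar b_x>\delta/(2T)$, or $F$ contains a long edge with head in $(\Lambda\setminus D)\cup\{\g\}$.
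\end{enumerate}
Property (a) holds because $Y(F)\subset B_{j+1}\setminus B_j$. For (b), note that $\omega$ has an open edge $xy$ with $x\in B_0$ and $y\in(\Lambda\setminus D)\cup\{\g\}$. If this edge is short, then $\bar b_x>\delta/(2T)$. If it is not in $F$, then $y\in C'$ and $\bar b_y>\delta$. Otherwise it is a long edge of $F$.

The map $\omega\mapsto(\omega',F)$ is injective. Comparing weights in \eqref{eq:rc}, we get
\begin{equation}\label{eq:surgery}
m^1_o(\Lambda,b)\leq\Psi\Big[a_o\one_{o\notin\cC}\sum_F\prod_{xy\in F}\big(e^{2J_{xy}a_xa_y}-1\big)\Big].
\end{equation}
Here $W=(C_o\cap D)^+$, and $F$ ranges over the sets of edges from $C_o\cap W$ to $\cC\cup\{\g\}$ that satisfy (a) and (b) with $C'=C_o$ and $G=\cC$.

\medskip\noindent\emph{Step 3: the sum over $F$.}
We bound the indicator of (a) by
\[
\exp\big(\kappa a(C_o)+\kappa a(\cC\cap W)-\kappa r\,a(Y(F))\big).
\]
The sum then factorises into a sum over regular edges and a sum over the others. For $y\in\Lambda\setminus C_o$, put
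\[
q_y=\sum_{\substack{x\in C_o\cap W\\(x,y)\text{ regular}}}J_{xy}a_x,\qquad f_y=2\sum_{\substack{x\in C_o\cap W\\(x,y)\text{ not regular}}}J_{xy}a_x.
\]
Since $q_y\leq T$, our choice of $r$ gives $e^{-\kappa ra_y}(e^{2q_ya_y}-1)\leq2q_ya_ye^{-a_y/\kappa}\leq\kappa q_y$. So the regular edges contribute
\[
\prod_{y\in\cC}\Big(1+e^{-\kappa ra_y}\big(e^{2q_ya_y}-1\big)\Big)\leq e^{\kappa\sum_yq_y}\leq e^{\kappa a(C_o)}.
\]
The sum over all sets of non-regular edges equals $\exp((f,\zeta)+2(b,a)_{C_o\cap W})$, and $2b\leq\kappa$ on $W$ by \eqref{eq:deep}. Requiring a given edge $xy$ to be present multiplies this sum by at most $2J_{xy}a_xa_y$. Using (b), we conclude that the sum over $F$ in \eqref{eq:surgery} is at most $e^{3\kappa a(C_o)}X_1X_2X_3$, where
\[
X_1=e^{\kappa(\one_W,\zeta)},\qquad X_2=e^{(f,\zeta)},\qquad X_3=\sum_{x\in C_o}\Big(\frac{2T}{\delta}\bar b_x+2a_xb_x+2a_x\sum_{y\in\Lambda\setminus D}J_{xy}\zeta_y\Big).
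\]

\noindent\emph{Step 4: integration outside $C_o$.}
Condition on the event $o\notin\cC$, on $C_o$ and on $a|_{C_o}$. This determines $W$ and $f$. The remaining environment is $(\Lambda\setminus C_o,b,J(a\one_{C_o}))$. By Lemma~\ref{lem:mono}, the conditional law of $\zeta$ is dominated by its law under $\Psi$. By H\"older's inequality, it therefore suffices to bound the $L^3(\Psi)$ norms of $X_1,X_2,X_3$, viewed as functions of $\zeta$ alone.

For $X_1$, apply Theorem~\ref{thm:comparison} with $w=3\kappa\one_W$, and then Jensen's inequality. Since $W\subset D^+$, the bound \eqref{eq:deep} gives
\[
\log\|X_1\|_3\leq\kappa\sum_{x\in W}m^2_x(\Lambda,b)\leq\kappa|C_o|.
\]

For $X_2$, recall that $\zeta$ is a conditional mean of $\varphi$. Jensen's inequality, convexity of the log-partition function and Lemma~\ref{lem:reg} give
\[
\log\|X_2\|_3\leq\tfrac13\log\langle e^{3(f,\varphi)}\rangle^b_\Lambda\leq\big(f,m^1(\Lambda,b+3f)\big)\leq C_1\big(f,\,1+\bar b+3Qf\big).
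\]
By \eqref{eq:harnack} and \eqref{eq:deep}, $C_1(f,\bar b)\leq4C_1(\bar b,a)_{C_o\cap W}\leq\kappa a(C_o)$. The $\ell^2$ operator norm of a symmetric non-negative matrix is at most its largest row sum. Hence
\[
(f,1)\leq2\sum_{x\in C_o}a_x(\eps_T+\one_{a_x>T}),\qquad(f,Qf)\leq2(f,f)\leq16\sum_{x\in C_o}a_x^2(\eps_T^2+\one_{a_x>T}).
\]
Together with \eqref{eq:T}, this yields $\log\|X_2\|_3\leq2\kappa\psi(C_o)$.

For $X_3$, Lemma~\ref{lem:reg} gives $\|\zeta_y\|_3\leq2C_1\bar b_y/\delta$ when $y\notin D$. By \eqref{eq:harnack},
\[
\|X_3\|_3\leq C\sum_{x\in C_o}(1+a_x)\bar b_x.
\]

Finally, $a_o(1+a_x)\leq Ce^{\kappa\psi(C_o)}$ for $x\in C_o$. Inserting these bounds in \eqref{eq:surgery}, we obtain
\[
m^1_o(\Lambda,b)\leq C\,\Psi\Big[\one_{o\notin\cC}\,e^{7\kappa\psi(C_o)}\sum_{x\in C_o}\bar b_x\Big].
\]
Lemma~\ref{lem:finite} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
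Define
\[
H(x,y)=\lim_{\Lambda\nearrow V}\Psi^1_{\Lambda,0}\big[e^{7\kappa\psi(C_x)}\one_{y\in C_x}\big].
\]
The limit is increasing by Lemma~\ref{lem:mono}, so $H$ is well defined, symmetric and $\Gamma$-invariant. Since $|C_x|\leq\kappa^{-1}e^{\kappa\psi(C_x)}$ and $8\kappa\leq c_0$, Proposition~\ref{prop:tails} shows that $H$ has bounded row sums. By \eqref{eq:dom} and Proposition~\ref{prop:cut},
\[
|\langle\varphi_x\rangle^h_\Lambda|\leq m_x(\Lambda,|h|)\leq m^1_x(\Lambda,|h|)\leq C(HQ|h|)_x.
\]
So \eqref{eq:main} holds with the symmetric kernel $K=CQHQ$.

The limit points of $\langle\cdot\rangle^0_\Lambda$ are tempered Gibbs measures, by the proof of Lemma~\ref{lem:small}. For uniqueness, note that $\langle\cdot\rangle^h_\Lambda$ and $\langle\cdot\rangle^0_\Lambda$ are both dominated by $\langle\cdot\rangle^{|h|}_\Lambda$. They can therefore be coupled so that, for each $x$, the mean distance between the two spins at $x$ is at most $3(K|h|)_x$. If $\nu$ is a tempered Gibbs measure, the DLR equations then couple $\nu$ with $\langle\cdot\rangle^0_\Lambda$ so that this mean distance is at most
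\[
3\sup_v\nu[|\varphi_v|]\sum_{y\in\Lambda,\,z\notin\Lambda}K(x,y)J_{yz}.
\]
By dominated convergence, this tends to $0$ as $\Lambda\nearrow V$. So $\nu$ is the limit of $\langle\cdot\rangle^0_\Lambda$.

Lastly, take $h=t\one_{\{y\}}$ in \eqref{eq:main}, divide by $t$ and let $t\downarrow0$. This gives $\langle\varphi_x\varphi_y\rangle^0_\Lambda\leq K(x,y)$. By Lemma~\ref{lem:reg} the two-point functions converge as $\Lambda\nearrow V$, so the susceptibility is finite.
\end{proof}

\section{Proof of Corollary \ref{cor:decay}}\label{sec:cor}

Once (i) is established, the decay estimates follow from the classical iteration arguments of \cite{Sim,AN}. We write $\tau(x,y)=\langle\varphi_x\varphi_y\rangle_\beta$.

\begin{proof}[Proof of (i)]
Let $x\in S\subset\Lambda$. Under $\Psi_{\Lambda,b}$, let $G$ be the set of vertices of $\Lambda\setminus S$ joined to $\g$ by an open path avoiding $S$, and put $b'=b+J(a\one_G)$. Given $G$ and $a|_G$, the remaining environment is $(\Lambda\setminus G,\,b'\one_S,\,b'\one_{\Lambda\setminus S})$. By Lemma~\ref{lem:mono} and \eqref{eq:main}, the conditional mean of $\zeta_x$ is at most $\sum_{y\in S}K(x,y)b'_y$. Since $G\subset\cC\setminus S$, averaging gives
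\begin{equation}\label{eq:simon}
m_x(\Lambda,b)\leq\sum_{y\in S}K(x,y)\Big(b_y+\sum_{z\in\Lambda\setminus S}J_{yz}\,m_z(\Lambda,b)\Big).
\end{equation}
Take $b=t\one_{\{v\}}$, divide by $t$, and let $t\downarrow0$ and then $\Lambda\nearrow V$.
\end{proof}

For the other two parts, fix $\eps\in(0,1/2)$. By dominated convergence, each $x$ lies in a finite set $S_x$ such that the kernel
\[
B(x,z)=\one_{z\notin S_x}\sum_{y\in S_x}K(x,y)J_{yz}
\]
has row sums at most $\eps$. We take the pairs $(x,S_x)$ to be images under $\Gamma$ of finitely many pairs. In particular, the sets $S_x$ have bounded diameter.

\begin{proof}[Proof of (ii)]
Let $K_0(x,y)=K(x,y)\one_{y\in S_x}$. For finitely supported $b$, the bounded vector $m=\sup_\Lambda m(\Lambda,b)$ satisfies $m\leq K_0b+Bm$ by \eqref{eq:simon}. Hence $m\leq K'b$, where $K'=\sum_{n\geq0}B^nK_0$, and consequently $\tau\leq K'$. For small $c_1>0$ and all $x$,
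\[
\sum_zB(x,z)e^{c_1\dist(x,z)}\leq2\eps,\qquad\sum_zJ_{xz}e^{c_1\dist(x,z)}\leq\tfrac32.
\]
So the row sums of $K'$, $K'J$ and $QJ$, weighted by $e^{c_1\dist}$, are bounded. This proves the first claim.

For the second, let $c=c_1/5$, $b=|h^\eta|$ and $n=\dist(x,y)$. Then
\[
m_x(\Lambda,b)\leq\sum_{z\notin\Lambda}(K'J)(x,z)e^{c\dist(x,z)}\leq Ce^{-4cn},\qquad\bar b_x\leq C,\qquad\bar b_y\leq Ce^{cn}.
\]
We use the Edwards--Sokal coupling and Lemma~\ref{lem:finite}, and then the Cauchy--Schwarz inequality:
\[
\langle\varphi_x\varphi_y\rangle^{h^\eta}_\Lambda\leq\langle\varphi_x\varphi_y\rangle^b_\Lambda\leq\langle\varphi_x\varphi_y\rangle^0_\Lambda+\Psi_{\Lambda,b}[\zeta_x\zeta_y]\leq\tau(x,y)+\big(m_x(\Lambda,b)\,\langle a_xa_y^2\rangle^b_\Lambda\big)^{1/2}.
\]
Lemma~\ref{lem:reg} gives $\langle a_xa_y^2\rangle^b_\Lambda\leq Ce^{2cn}$, so the right-hand side is at most $Ce^{-cn}$.
\end{proof}

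\begin{proof}[Proof of (iii)]
Take $\eps=2^{-p-1}$, and consider the bounded function $M(R)=\sup\{\tau(x,v):\dist(x,v)\geq R\}$, with $\sup\emptyset=0$. If $R$ is large and $\dist(x,v)\geq R$, then (i) gives $\tau(x,v)\leq\sum_zB(x,z)\tau(z,v)$. The terms with $\dist(x,z)\leq R/2$ contribute at most $\eps M(R/2)$. For the other terms $B(x,z)\leq CR^{-p}$, and $\sum_z\tau(z,v)\leq C$. Thus
\[
R^pM(R)\leq\tfrac12(R/2)^pM(R/2)+C
\]
for large $R$, and $R^pM(R)$ is bounded. For the lower bound, $\tau(x,y)\geq\langle\varphi_x\varphi_y\rangle^0_{\{x,y\}}\geq c'J_{xy}$.
\end{proof}

\begin{remark}\label{rem:positive}
The proof of (i) also shows that $\beta_c>0$. Let $\rho$ be any admissible measure, and replace $J$ by $\beta J$ with $\beta\leq1$. Lemma~\ref{lem:reg} gives $m_x(\Lambda,t\one_{\{x\}})\leq Ct$ for all $t\geq0$, uniformly in $\beta$; for $t\leq1$, bound the derivative in $t$ by the second moment. The argument for \eqref{eq:simon} with $S=\{x\}$ then gives $m\leq C(b+\beta Jm)$. If $C\beta<1$, iterating yields \eqref{eq:main}, and hence uniqueness.
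\end{remark}

\end{document}
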